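# The Bayes-Optimal Error of Two-Layer Networks of Proportional Width is Given by a Replica-Symmetric Formula

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper studies Bayes-optimal learning of a two-layer neural network whose width grows with the input dimension, from a number of samples proportional to the number of weights. We determine the limiting mutual information (MI) and minimum mean-square error (MMSE) in three settings: proportional width when the activation has no quadratic Hermite component (such as tanh), sublinear width with a general activation, and width above twice the dimension for ReLU-type activations with Gaussian weights and equal readouts. In the first two settings the result confirms predictions from statistical physics. In the third, where the existing prediction rests on an approximation, we give an exact formula in terms of a least-squares problem from free probability.

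## I. Introduction

A two-layer network with input dimension $d$ and width $k$ computes
$$f(x)=\frac1{\sqrt k}\sum_{i=1}^k v_i\,\sigma(w_i^Tx).$$
The activation $\sigma$ and the readouts $v_i$ are known. The weight vectors $w_i$ are the rows of an unknown random matrix $W\in\mathbb R^{k\times d}$, which has $N=kd$ entries. The learner receives $m$ samples $(x_\mu,y_\mu)$, with
$$y_\mu=\varphi(f(x_\mu))+z_\mu ,$$
where the $x_\mu\sim\mathcal N(0,I_d)$ and $z_\mu\sim\mathcal N(0,1)$ are independent of each other and of $W$. A linear $\varphi$ gives regression, and a multiple of the sign function gives noisy classification.

We let $d,k\to\infty$ with $m/N\to\alpha\in(0,\infty)$, which is the scale on which the nonlinear part of $f$ starts to be learned. The goal is to find the limits of
$$\frac1N I(W;y^m\mid x^m)\qquad\text{and}\qquad \mathsf{mmse}\big(f(x)\mid x,x^m,y^m\big),$$
where $x$ is a fresh input.

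For $k$ proportional to $d$, this regime was left open by Cui, Krzakala and Zdeborová [5]. It has since been solved for the quadratic activation [7], [8]. For general activations, Barbier, Camilli, Nguyen, Pastore and Skerk [9] derived a formula by the replica method. They conjecture that it is exact when the second Hermite coefficient of $\sigma$ vanishes. Otherwise their derivation approximates a matrix integral that couples $W$ with $W^TW$.

We prove the conjectured formula, and we evaluate the matrix integral exactly when $k/d$ has a limit larger than two. The starting point is the method of Reeves and Pfister [1] for compressed sensing, which follows the MI as observations are added one at a time.

### A. The Replica-Symmetric Formula

Expand $\sigma=\sum_\ell a_\ell h_\ell$ in the orthonormal Hermite polynomials. Let $P$ be the law of $\sqrt d\,W_{11}$, and let $\nu$ be the limiting empirical law of the readouts. With $G,G',Z$ independent standard Gaussians and $\rho$ as specified below, set
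$$\Psi(E)=I\Big(G';\,\varphi\big(\sqrt{\rho-E}\,G+\sqrt E\,G'\big)+Z\;\Big|\;G\Big),\qquad 0\le E\le\rho,$$
and $\Psi(E)=\Psi(\rho)$ for $E>\rho$. For $\varphi(t)=t/\sqrt\Delta$ and $E\le\rho$, this is $\frac12\log(1+E/\Delta)$.

The formula involves an order parameter $\theta$, a cost $\mathsf C(\theta)$ and an error $\mathsf E(\theta)$. These take two forms, matching the two cases of Assumption 3 below.

**Case (a).** Put $\rho=\mathbb E[\sigma(G)^2]\int v^2d\nu$ and $g(q)=\sum_{\ell\ge2}a_\ell^2q^\ell$. For $X\sim P$, let
$$I_P(r)=I(X;\sqrt rX+Z),\qquad c(q)=\sup_{r\ge0}\Big\{I_P(r)-\frac r2(1-q)\Big\}.$$
Here $\theta$ is a measurable function $q:\mathbb R\to[0,1]$, and
$$\mathsf C(\theta)=\int c(q(v))\,d\nu,\qquad \mathsf E(\theta)=\int v^2\big[g(1)-g(q(v))\big]\,d\nu .$$

**Case (b).** Let $\gamma=\lim k/d$, and put $\rho=\mathbb E[\sigma(G)^2]+\gamma a_2^2$ and $g(q)=\sum_{\ell\ge3}a_\ell^2q^\ell$. Let $W,Z_0\in\mathbb R^{k\times d}$ and $Z_1\in\mathbb R^{d\times d}$ have independent $\mathcal N(0,1/d)$ entries. For $t,r\ge0$ define
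$$S=W^TW,\qquad Y=\sqrt t\,S+\tfrac12(Z_1+Z_1^T),\qquad B=\sqrt r\,W+Z_0, \tag{1}$$
$$M_\star(t,r)=\inf_{\mathsf p}\lim_{d\to\infty}\frac1k\,\mathbb E\big\|S-\mathsf p(Y,B^TB)\big\|_F^2,$$
$$I_\star(t,r)=\frac12\log(1+r)+\frac12\int_0^tM_\star(u,r)\,du .$$
The infimum is over real polynomials in two noncommuting variables. The inner limit is a quadratic function of the coefficients of $\mathsf p$, given by Wick's formula [23]. Thus $M_\star$ is a decreasing limit of explicit finite least-squares problems. Here $\theta=(q,e)\in[0,1]^2$, and
$$\mathsf C(\theta)=\sup_{t,r\ge0}\Big\{I_\star(t,r)-\frac t2e-\frac r2(1-q)\Big\},\qquad \mathsf E(\theta)=a_2^2e+g(1)-g(q).$$

**Definition 1.** The replica-MI and replica-MMSE functions are
$$\mathcal I_{\rm RS}(\alpha)=\inf_\theta\big\{\mathsf C(\theta)+\alpha\Psi(\mathsf E(\theta))\big\},\qquad \mathcal M_{\rm RS}(\alpha)=\Psi^{-1}\big(\mathcal I'_{\rm RS}(\alpha)\big),$$
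where the inverse is taken on $[0,\rho]$.

Since $\mathcal I_{\rm RS}$ is concave, $\mathcal M_{\rm RS}$ is defined for all but countably many $\alpha$. It equals $\mathsf E(\theta)$ for any minimizer $\theta$.

### B. Statement of Main Result

**Assumption 1 (Activation and Output).** The function $\sigma$ is measurable, has polynomial growth, and satisfies $\mathbb E\sigma(G)=0<\mathbb E\sigma(G)^2$. The function $\varphi$ is nondecreasing, nonconstant and of at most linear growth.

**Assumption 2 (Weights).** The entries of $\sqrt d\,W$ are i.i.d. Their law $P$ is symmetric with unit variance, and is either Gaussian or compactly supported. The readouts are uniformly bounded, and their empirical law converges to $\nu\ne\delta_0$.

**Assumption 3 (Width).** We have $k\to\infty$ and $k=O(d)$, and one of the following holds.

- (a) Either $a_2=0$ or $k=o(d)$.
- (b) $k/d\to\gamma>2$, the law $P$ is Gaussian, all $v_i=1$, and $a_\ell=0$ for odd $\ell\ge3$.

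**Theorem 1.** Under Assumptions 1–3, if $m/N\to\alpha\in(0,\infty)$, then:

(i) $\frac1NI(W;y^m\mid x^m)\to\mathcal I_{\rm RS}(\alpha)$.

(ii) If $\mathcal I_{\rm RS}$ is differentiable at $\alpha$, then $\mathsf{mmse}(f(x)\mid x,x^m,y^m)\to\mathcal M_{\rm RS}(\alpha)$.

**Remark 1.** Case (a) contains all odd activations, such as tanh, erf and sign, at every width ratio. Case (b) contains the centered versions of ReLU, leaky ReLU, GELU, SiLU and softplus. At proportional width with $a_2\neq0$, nothing is claimed outside case (b). The condition $\gamma>2$ is used only in Theorem 4.

**Remark 2.** In case (a) with $g\ne0$, the theorem implies a phase transition. Let $E_0=g(1)\int v^2d\nu$, the error of the best linear approximation to $f$. The bound $I_P(r)\ge r/2-Cr^2$ gives $c(q)\ge q^2/(16C)$. Also $g(q)\le g(1)q^2$, and $\Psi$ is concave. Hence $q\equiv0$ is optimal for small $\alpha$, and the limiting MMSE equals $E_0$ up to a positive threshold. The threshold is finite, because $\mathcal I_{\rm RS}(\alpha)/\alpha\to0$.

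### C. Related Work

The replica analysis of two-layer networks goes back to Schwarze [2]. Rigorous formulas are known for one neuron [4] and for a fixed number of neurons [3]. At proportional width with $O(d)$ samples, the network is equivalent to a generalized linear model [5], [6]. With order $d^2$ samples, the quadratic activation reduces to matrix sensing with a rotationally invariant prior [7], [8]. To our knowledge, the formula for other activations at proportional width had only been derived heuristically or under unproved hypotheses [9].

Several ideas in the proof come from earlier work.

- Obtaining posterior decoupling from the second difference of the MI, and Gaussianity of a new observation from decoupling, is due to [1].
- The function $\Psi$ and its concavity appear in [4]. The use of a pointwise central limit theorem to prove universality follows [15], [8].
- Hamilton–Jacobi equations for inference, and concentration at points of contact with a smooth function, were developed in [12], [13]. Section VII also uses the expanding-flow argument of adaptive interpolation [14].
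- Reductions of factorization models to rank one are known for matrices of slowly growing rank [10] and for even-order tensors of fixed rank [11].
- Langevin dynamics for convex matrix models was used in [16], [17].

### D. Notation

The letter $C$ denotes constants that do not depend on $d$, and information is measured in nats. Norms and inner products of functions of $x$ are those of $L^2(\mathcal N(0,I_d))$. For matrices with $k$ rows we write $\langle A,A'\rangle=\frac1k\operatorname{tr}(A^TA')$ and $|A|^2=\langle A,A\rangle$.

We fix $K$ such that $\mathbb P(\|W\|_{\rm op}>K)$ is exponentially small in $d$. A *replica* is a draw from the posterior that is conditionally independent of everything else given the observations. Its unconditional law is the prior.

## II. Overview of Main Steps in Proof

### A. Properties of Finite-Length Sequences

We supplement the samples with the observation $\sqrt{sN}f+\mathcal Z$, where $s\ge0$ and $\mathcal Z$ is white noise on $L^2(\mathcal N(0,I_d))$. Let $\mathcal D_{m,s}$ consist of this observation and the first $m$ samples. Define
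$$I_m=I(W;\mathcal D_{m,s}),\qquad I'_m=I_{m+1}-I_m,\qquad I''_m=I'_{m+1}-I'_m,$$
and the posterior variance
$$V_{m,s}=\mathbb E\big[\|f-\mathbb E[f\mid\mathcal D_{m,s}]\|^2\mid\mathcal D_{m,s}\big].$$

We have $I'_m=h(y_{m+1}\mid\mathcal D_{m,s},x_{m+1})-h(z_1)$. Since future samples are exchangeable, it follows as in [1] that
$$I''_m=-I\big(x_{m+1},y_{m+1};\,x_{m+2},y_{m+2}\mid\mathcal D_{m,s}\big)\le0. \tag{2}$$

Interpolate $I_m/N$ linearly in $\alpha=m/N$, and call the result $\mathcal I_d(\alpha,s)$. These functions are concave in each variable and uniformly Lipschitz. Every subsequence therefore has a further subsequence that converges locally uniformly to some function $\mathcal I(\alpha,s)$.

### B. Asymptotic Constraints

The first constraint relates the information in one more sample to the posterior variance.

**Theorem 2.** Suppose that $\mathcal I_d\to\mathcal I$ and $m/N\to\alpha>0$ along a subsequence, and fix $s\ge0$.

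(i) If $\partial_\alpha\mathcal I(\alpha,s)$ exists, then $\mathbb E\Psi(V_{m,s})\to\partial_\alpha\mathcal I(\alpha,s)$.

(ii) If $s>0$ and $\partial_s\mathcal I(\alpha,s)$ exists, then $V_{m,s}\to2\partial_s\mathcal I(\alpha,s)$ in $L^1$.

In particular, $\partial_\alpha\mathcal I=\Psi(2\partial_s\mathcal I)$ almost everywhere.

The second constraint is a boundary condition at $\alpha=0$.

**Theorem 3.** For every $s\ge0$,
$$\mathcal I_d(0,s)\to J(s):=\inf_\theta\Big\{\mathsf C(\theta)+\frac s2\mathsf E(\theta)\Big\}.$$

In case (b), the proof of Theorem 3 needs the solution of the matrix model (1).

**Theorem 4.** In the model (1), if $k/d\to\gamma>2$, then
$$\frac1k\mathsf{mmse}(S\mid Y,B)\to M_\star(t,r),\qquad \frac1NI(W;Y,B)\to I_\star(t,r).$$

### C. Uniqueness of Limit

Section VII shows that these two constraints, together with concavity in $s$, determine $\mathcal I(\alpha,0)$. No assumption on the number of phase transitions is needed.

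## III. Properties of MI and MMSE

The lemmas in this section are proved in the Appendix.

### A. Gaussian Channels

Let $U$ be a square-integrable random element of a separable Hilbert space, and let $Z$ be white noise. We use the following standard facts [18], [19], which also hold conditionally on side information.

- The function $s\mapsto I(U;\sqrt sU+Z)$ is concave, with derivative equal to half the MMSE. In particular it is at most $\frac s2\mathbb E\|U-\mathbb EU\|^2$.
- In finite dimension, the derivative of the MMSE is $-\mathbb E\|\mathsf{Cov}\|_F^2$, where $\mathsf{Cov}$ is the posterior covariance.
- For the observation $R^{1/2}U+Z$, the gradient of the MI in $R$ is $\frac12\mathbb E\,\mathsf{Cov}$. The MI is jointly concave in the signal-to-noise ratios of parallel channels.

With $\mathbb E'$ denoting expectation over an independent copy $U'$, the information density between $U$ and $U+Z$ is
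$$\imath=-\log\mathbb E'\exp\big(-\tfrac12\|U-U'\|^2-Z\cdot(U-U')\big). \tag{3}$$
Its gradient in $Z$ is $U-\mathbb E[U\mid U+Z]$.

**Lemma 5.** For jointly distributed $U,\tilde U$ and $0<\eta\le\frac12$,
$$I(U;U+Z)\le I(\tilde U;\tilde U+Z)+\eta\,\mathbb E\|\tilde U\|^2+\frac1{2\eta}\mathbb E\|U-\tilde U\|^2 .$$

**Lemma 6.** The function $\Psi$ is continuous, concave and strictly increasing on $[0,\rho]$.

### B. Properties of the Network

Define
$$f_L(x)=\frac1{\sqrt k}\sum_iv_i\sum_{\ell=1}^La_\ell\|w_i\|^\ell h_\ell\Big(\frac{w_i^Tx}{\|w_i\|}\Big),\qquad T_\ell(W)=\frac1{\sqrt k}\sum_iv_iw_i^{\otimes\ell}.$$
The Hermite isometry identifies $f_L$ with $(a_\ell T_\ell)_{1\le\ell\le L}$.

**Lemma 7.**

(i) $\limsup_d\mathbb E\|f-f_L\|^2\le C\sum_{\ell>L}a_\ell^2$, with $C$ independent of $L$.

(ii) For $\ell\ge2$, we have $\|T_\ell(W)-T_\ell(\tilde W)\|\le C_\ell|W-\tilde W|$ whenever both matrices have operator norm at most $K$.

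(iii) $\|T_\ell\|^2\to\int v^2d\nu$ in $L^1$ if $\ell\ne2$ or $k=o(d)$. Moreover, $\|f\|^2\to\rho$ in $L^1$.

**Lemma 8.** Let $f^1,\dots,f^p$ be arbitrarily coupled copies of $f$, independent of $x$. For any fixed linear combination $h$ of them,
$$\mathbb E_xe^{\mathrm ih(x)}-e^{-\|h\|^2/2}\to0\quad\text{in probability}.$$

In particular, $f(x)$ converges in law to $\mathcal N(0,\rho)$. Its second moment converges too, so $f(x)^2$ and $\varphi(f(x))^2$ are uniformly integrable.

Let $\mathsf n$ be the standard Gaussian density and let $f'$ be a replica given data $\mathcal D$. The predictive density of a new sample $(x,y)$ is $p(y\mid\mathcal D,x)=\mathbb E_{f'}\mathsf n(y-\varphi(f'(x)))$. Jensen's inequality gives
$$0\le-\log\big(\sqrt{2\pi}\,p(y\mid\mathcal D,x)\big)\le\tfrac12\mathbb E_{f'}\big(y-\varphi(f'(x))\big)^2 . \tag{4}$$
The logarithm of the predictive density is therefore uniformly integrable.

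### C. Concentration of MI Density

**Lemma 9.** For fixed $s$ and $m=O(N)$, the information density $\imath_{m,s}$ between $W$ and $\mathcal D_{m,s}$ satisfies $\mathbb E|\imath_{m,s}-\mathbb E\imath_{m,s}|=o(N)$.

## IV. Proof of Theorem 2

In this section we write $\mathcal D=\mathcal D_{m,s}$ and $V=V_{m,s}$.

### A. Weak Decoupling

**Lemma 10.** If $I''_m\to0$, then a replica $f'$ satisfies $\langle f,f'\rangle-(\rho-V)\to0$ in $L^1$.

*Proof.* Put $Q=\langle f,f'\rangle$ and $\xi_j=y_{m+j}f'(x_{m+j})$ for $j=1,2$. Let $\xi_j^b$ be $\xi_j$ clipped to $[-b,b]$.

Given $(W,\mathcal D,f')$, the two new samples are i.i.d. Conditioning on $f'$ does not change the MI in (2). Pinsker's inequality therefore gives
$$\mathbb E\,\mathsf{Var}\big(\mathbb E[\xi_1^b\mid f,f']\;\big|\;\mathcal D,f'\big)=\mathbb E\,\mathsf{Cov}(\xi_1^b,\xi_2^b\mid\mathcal D,f')\le Cb^2\sqrt{|I''_m|}.$$

The variable $\xi_1$ is uniformly integrable, and $\varphi$ is continuous almost everywhere. Lemma 8 thus yields $\mathbb E[\xi_1\mid f,f']-\kappa Q\to0$ in $L^1$, where $\kappa=\mathbb E[G\varphi(\sqrt\rho G)]/\sqrt\rho>0$. Letting $d\to\infty$ and then $b\to\infty$, we obtain
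$$\mathbb E\big|Q-\mathbb E[Q\mid\mathcal D,f']\big|\to0.$$

By symmetry, $Q-\mathbb E[Q\mid\mathcal D,f]\to0$ in $L^1$. Take the conditional expectation of this difference given $(\mathcal D,f')$. Since $f$ and $f'$ are conditionally independent, the result is $\mathbb E[Q\mid\mathcal D,f']-\mathbb E[Q\mid\mathcal D]$, which therefore also tends to zero in $L^1$. Finally, $\mathbb E[Q\mid\mathcal D]=\mathbb E[\|f\|^2\mid\mathcal D]-V$, and Lemma 7(iii) applies. ∎

### B. Information in a New Sample

**Lemma 11.** If $I''_m\to0$, then $I'_m-\mathbb E\Psi(V)\to0$.

*Proof.* Pass to a subsequence on which $V$ converges in law to a random variable $E\in[0,\rho]$. Let $f^0=f$, and let $f^1,\dots,f^p$ be replicas. By Lemmas 8 and 10, $(f^j(x))_{0\le j\le p}$ converges in law to
$$\big(\sqrt{\rho-E}\,G+\sqrt E\,G_j\big)_{0\le j\le p},$$
where the standard Gaussians $G,G_j$ are independent of each other and of $E$.

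The predictive density differs from $\frac1p\sum_{j=1}^p\mathsf n(y-\varphi(f^j(x)))$ by at most $p^{-1/2}$ in $L^2$. The same holds in the scalar problem that defines $\Psi(E)$. Hence $p(y\mid\mathcal D,x)$ converges in law to its scalar counterpart. By (4), its expected logarithm converges as well, which says that $I'_m\to\mathbb E\Psi(E)$. ∎

### C. Final Steps in Proof of Theorem 2

If $\partial_\alpha\mathcal I(\alpha,s)$ exists, concavity forces both $I'_m$ and $I'_{m+1}$ to converge to it. Then $I''_m\to0$, and Lemma 11 proves (i).

For (ii), add an independent white-noise observation of strength $\delta$. Its MI with $W$ under the posterior given $\mathcal D$ is $\mathbb E[\imath_{m,s+\delta}-\imath_{m,s}\mid\mathcal D]$, and is at most $\delta NV/2$. By Lemma 9,
$$V\ge\frac2\delta\big[\mathcal I(\alpha,s+\delta)-\mathcal I(\alpha,s)\big]-o_{L^1}(1).$$
Since $\delta$ is arbitrary, $\mathbb E(2\partial_s\mathcal I-V)_+\to0$. Concavity in $s$ also gives $\mathbb EV\to2\partial_s\mathcal I$. Together these prove (ii). ∎

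## V. Proof of Theorem 3

### A. Further Definitions

By Lemmas 5 and 7(i), we may replace $f$ by $f_L$. The corresponding truncations of $g$ converge uniformly on $[0,1]$, so we may assume that $g$ is a polynomial. The component $T_1$ lies in $\mathbb R^d$ and carries at most $\frac d2\log(1+Csk)=o(N)$ nats, so we discard it.

Let $T=(a_\ell T_\ell)$, where $\ell$ ranges over the degrees present in $g$. Set $t=0$ in case (a), and $t=sa_2^2$ in case (b). For $u\ge0$ and a $k\times k$ matrix $R\succeq0$, let $\mathcal O$ be the observation of
$$U=\big(\sqrt{uN}\,T(W),\ \sqrt d\,R^{1/2}W,\ \sqrt{td}\,W^TW\big)$$
in standard Gaussian noise. Put $F(u,R)=I(W;\mathcal O)/N$. We need the limit of $F(s,0)$.

Unless stated otherwise, we clip the singular values of $W$ at $K$. For bounded $u$ and $\|R\|_{\rm op}$, this changes $F$ by $o(1)$, by Lemma 5. Clipping is a contraction for $|\cdot|$ and commutes with signed permutations of the rows. After clipping, $\mathbb EWW^T=(1-o(1))I\preceq I$.

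Let $W'$ be a replica given $\mathcal O$, and define
$$\widehat W=\mathbb E[W\mid\mathcal O],\qquad \Sigma=\mathbb E[WW^T\mid\mathcal O]-\widehat W\widehat W^T,\qquad Q=WW'^T,$$
$$\Lambda(A)=\frac1k\sum_{i,j}v_iv_j\,g(A_{ij}).$$
Then
$$\partial_uF=\tfrac12\mathbb E\big[\Lambda(WW^T)-\Lambda(Q)\big],\qquad \nabla_RF=\tfrac12\mathbb E\Sigma=\tfrac12\mathbb E[WW^T-Q]. \tag{5}$$
By Lemma 7(iii), $\mathbb E\Lambda(WW^T)\to g(1)\int v^2d\nu$.

The function $F_d(r)=F(0,rI)$ converges to a limit $F_\infty(r)$. This limit is $I_P(r)$ in case (a), and is $I_\star(t,r)$ in case (b) by Theorem 4. Define
$$j(\lambda)=\min_{q\in[0,1]}\sup_{r\ge0}\Big\{F_\infty(r)-\frac r2(1-q)+\frac\lambda2\big(g(1)-g(q)\big)\Big\}.$$
We will show that
$$F(s,0)\to\int j(sv^2)\,d\nu. \tag{6}$$

### B. Upper Bound

Consider case (b). Fix $q\in[0,1]$ and follow the path $R=(s-u)g'(q)I$ for $0\le u\le s$. Since $g$ is even, nonnegative and convex,
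$$\Lambda(Q)\ge\frac1k\sum_ig(Q_{ii})\ge g(q)+g'(q)\big(\langle I,Q\rangle-q\big). \tag{7}$$
By (5), the derivative of $F$ along the path is at most $\frac12[g(1)-g(q)-(1-q)g'(q)]+o(1)$. Integrating, with $r=sg'(q)$,
$$F(s,0)\le F_d(r)-\frac r2(1-q)+\frac s2\big(g(1)-g(q)\big)+o(1).$$
Hence $\limsup F(s,0)\le j(s)$.

In case (a) we work with the unclipped matrix. Its rows are independent, so
$$I(W;\mathcal O)\le\sum_iI\big(w_i;\mathcal O\mid (w_j)_{j\ne i}\big).$$
The $i$th term is the MI of a one-neuron model with $u=\lambda:=sv_i^2$. For that model use the path $R=r_0+(\lambda-u)g'(q)$, with $r_0$ uniform on $[0,\varepsilon]$.

The formula for the derivative of the MMSE gives
$$\int_0^\infty\mathbb E\|\mathsf{Cov}(w\mid\mathcal O)\|_F^2\,dR\le1/d$$
for each $u$. Also,
$$\mathbb E\big[(Q-\|\widehat w\|^2)^2\mid\mathcal O\big]=\|\mathsf{Cov}\|_F^2+2\widehat w^T\mathsf{Cov}\,\widehat w .$$
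The negative part of $Q$ therefore tends to zero in probability, on average over $(u,r_0)$. All moments of $Q$ are bounded and $g$ is convex on $[0,\infty)$, so (7) holds on average up to $o(1)$.

The computation above now bounds the one-neuron MI by $d[j(\lambda)+\varepsilon/2+o(1)]$. The error is uniform for bounded $\lambda$, since the normalized MI and $j$ are uniformly Lipschitz in $\lambda$. Summing over $i$ and letting $\varepsilon\to0$ gives the upper bound in (6).

### C. Concentration of the Overlap

Order the neurons so that $|v_1|\ge|v_2|\ge\cdots$. For $A\succeq0$ with eigenvalues $\lambda_1\ge\lambda_2\ge\cdots$, put
$$\bar\Lambda(A)=\frac1k\sum_iv_i^2g(\lambda_i).$$
This is a symmetric convex function of the eigenvalues, and hence a convex function of $A$.

For $\ell\ge2$ we have $\sum_j|A_{ij}|^\ell\le((A^2)_{ii})^{\ell/2}\le(A^\ell)_{ii}$. Combining this with $|v_iv_j|\le(v_i^2+v_j^2)/2$ and von Neumann's trace inequality gives
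$$\Lambda(A)\le\frac1k\sum_iv_i^2\,[g(A)]_{ii}\le\bar\Lambda(A), \tag{8}$$
where $g(A)$ denotes the matrix polynomial.

Fix $\varepsilon>0$ and define, for $\tau\ge0$,
$$\Omega(\tau,R)=\frac12\max_{0\preceq A\preceq2I}\Big\{\tau\big[\bar\Lambda(I)-\bar\Lambda(A)\big]-\langle R,I-A\rangle-\varepsilon|A|^2\Big\}.$$
By strong concavity, the maximizer $\bar Q$ is unique and $\Omega$ is differentiable. Moreover, for symmetric $D$,
$$\partial_\tau\Omega=\tfrac12\big[\bar\Lambda(I)-\bar\Lambda(\bar Q)\big],\qquad \Omega(\tau,R+D)\le\Omega(\tau,R)-\tfrac12\langle D,I-\bar Q\rangle+\frac{|D|^2}{8\varepsilon}. \tag{9}$$

For $u\in[0,s]$, let
$$\Phi(u)=\min_{R\succeq0}\big\{F(u,R)+\Omega(s-u,R)\big\}.$$
The minimum is attained, because the choice $A=2I$ gives $\Omega\ge\frac12\langle R,I\rangle-C$.

When $k$ is proportional to $d$, the matrix $Q$ need not concentrate in the norm $|\cdot|$. However, only its large entries affect $\Lambda(Q)$, and the next lemma controls those.

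**Lemma 12.** At any minimizer $R$, we have $\mathbb E|\Lambda(Q)-\Lambda(\bar Q)|\to0$, uniformly in $u\in[0,s]$.

*Proof.* **Step 1: stationarity.** By uniqueness, $\bar Q$ commutes with every orthogonal matrix that commutes with $R$. Thus $\bar Q=\sum_\lambda q_\lambda\Pi_\lambda$, where the $\Pi_\lambda$ are the spectral projections of $R$.

For $\lambda>0$, stationarity in the direction $\Pi_\lambda$ gives $\mathbb E\langle\Pi_\lambda,\Sigma\rangle=\langle\Pi_\lambda,I-\bar Q\rangle$. On the kernel of $R$ we have $q_0=0$, and $\mathbb E\Sigma\preceq I$ always holds. Summing over eigenspaces,
$$\mathbb E\langle I,\Sigma\rangle\le\langle I,I-\bar Q\rangle. \tag{10}$$

Stationarity also shows that $q_\lambda\le1$. Increasing $q_\lambda$ is then feasible, and it cannot improve the maximum defining $\Omega$. Hence $\lambda\le sv_1^2g'(2)+2\varepsilon$, so that $\|R\|_{\rm op}\le C$.

**Step 2: test matrices.** If $g$ has no quadratic term, let $\mathcal A$ be the set of signed permutation matrices. Otherwise $k=o(d)$, and we let $\mathcal A$ be a $\frac12$-net of the operator-norm unit ball, of size at most $5^{k^2}$. In both cases $\log\#\mathcal A=o(N)$.

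Let $\mathcal A^+$ consist of $I$ and the matrices $I+(A+A^T)/2$ with $A\in\mathcal A$. Fix $\delta\in(0,1)$. For $A\in\mathcal A^+$, let $N\Delta_A(\mathcal O)$ be the MI, under the posterior given $\mathcal O$, between $W$ and a fresh observation $\sqrt{\delta d}A^{1/2}W+Z$. Then
$$\Delta_A\le\frac\delta2\langle A,\Sigma\rangle,\qquad \mathbb E\Delta_A=F(u,R+\delta A)-F(u,R)\ge\frac\delta2\langle A,I-\bar Q\rangle-\frac{\delta^2}{2\varepsilon}. \tag{11}$$
The last inequality follows from the minimality of $R$ and (9).

We claim that
$$\mathbb E\max_{A\in\mathcal A^+}|\Delta_A-\mathbb E\Delta_A|\to0,\qquad \mathbb E\max_{A\in\mathcal A}|\langle A,WW^T-I\rangle|\to0. \tag{12}$$

For large $d$, a bounded function of $W$ that is $C$-Lipschitz for $|\cdot|$ deviates from its mean by $\eta$ with probability at most $2e^{-c_\eta N}$. For Gaussian $P$ this is Gaussian concentration. For compactly supported $P$ it follows from concentration in Hamming distance [20], because $|W-\tilde W|^2$ is at most a constant times the fraction of entries that differ before clipping. A union bound gives the second claim.

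For the first claim, $N\Delta_A$ is the conditional expectation given $\mathcal O$ of a difference of two information densities of the form (3). By Lemma 7(ii) and Step 1, the corresponding signals $U$ have norm at most $C\sqrt N$ and are $C\sqrt N$-Lipschitz in $W$. Each $\imath/N$ is therefore $CN^{-1/2}$-Lipschitz in the noise, and its mean over the noise is bounded and $C$-Lipschitz in $W$. A union bound and Jensen's inequality complete the proof of (12).

Equations (11) and (12) give
$$\mathbb E\max_{A\in\mathcal A^+}\langle A,I-\bar Q-\Sigma\rangle\le\delta/\varepsilon+o(1).$$
By (10), the identity part of $A$ contributes a nonnegative amount in expectation. Removing it and using (12) again, we get
$$\mathbb E\max_{A\in\mathcal A}\langle A,\widehat W\widehat W^T-\bar Q\rangle\le\delta/\varepsilon+o(1). \tag{13}$$

**Step 3: stability of the posterior mean.** Let $\mathcal U$ be any random variable with $I(W;\mathcal U\mid\mathcal O)\le\log\#\mathcal A$, and put $\widehat W_{\mathcal U}=\mathbb E[W\mid\mathcal O,\mathcal U]$. With fresh noise $Z$, the chain rule gives
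$$\frac\delta2\mathbb E|W-\widehat W_{\mathcal U}|^2\ge\frac1NI\big(W;\sqrt{\delta d}\,W+Z\mid\mathcal O,\mathcal U\big)\ge\mathbb E\Delta_I-o(1).$$
By (10), (11) and orthogonality,
$$\mathbb E|\widehat W_{\mathcal U}-\widehat W|^2\le\delta/\varepsilon+o(1). \tag{14}$$

Let $A_*$ maximize $\langle A,Q-\bar Q\rangle$ over $\mathcal A$. Since $W$ and $W'$ are conditionally independent, (14) applies with $\mathcal U=(W',A_*)$. It lets us replace $W$ by $\widehat W$ in $\mathbb E\langle A_*,WW'^T\rangle$, with an error of at most $K\sqrt{\delta/\varepsilon}+o(1)$.

Next apply (14) to $W'$ with $\mathcal U=A_*$. This replaces $W'$ by $\widehat W$ at the same cost. Using (13) and letting $\delta\to0$ after $d\to\infty$, we conclude that
$$\mathbb E\max_{A\in\mathcal A}\langle A,D\rangle\to0,\qquad D:=Q-\bar Q .$$

**Step 4: conclusion.** The matrices $Q$, $\bar Q$ and $D$ have bounded operator norm.

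If $\mathcal A$ is the net, then $\max_A\langle A,D\rangle$ is at least the nuclear norm of $D$ divided by $2k$, and hence at least $|D|^2/C$. The lemma follows from $|\Lambda(Q)-\Lambda(\bar Q)|\le C|D|$.

Otherwise, note that each row and column of $D$ has at most $C/\eta^2$ entries larger than $\eta$ in absolute value. By König's edge-coloring theorem, these entries are covered by $C/\eta^2$ permutations. Therefore
$$\frac1k\sum_{i,j}|D_{ij}|^3\le C\eta+\frac C{\eta^2}\max_{A\in\mathcal A}\langle A,D\rangle,$$
and the left side tends to zero in $L^1$. Since $g$ has no quadratic term, $|g(a)-g(b)|\le C|a-b|(a^2+b^2)$ on bounded sets. Hölder's inequality gives
$$|\Lambda(Q)-\Lambda(\bar Q)|\le C\Big(\frac1k\sum_{i,j}|D_{ij}|^3\Big)^{1/3}.\qquad∎$$

### D. Final Steps in Proof of Theorem 3

The function $\Phi$ is Lipschitz. Wherever it is differentiable, (5) and (9) give
$$2\Phi'(u)=\mathbb E\Lambda(WW^T)-\bar\Lambda(I)+\bar\Lambda(\bar Q)-\mathbb E\Lambda(Q).$$
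By (8) and Lemma 12, this is at least $-o(1)$. Since $\Omega(0,0)=0$, we obtain
$$F(s,0)\ge\Phi(s)\ge\Phi(0)-o(1).$$

To bound $\Phi(0)$, let $R$ have eigenvalues $\lambda_1\ge\lambda_2\ge\cdots$. Let $R_r$ be obtained by capping them at $r$, and let $\Pi_{>r}$ project onto the eigenspaces with $\lambda_i>r$.

Because $R_r\preceq rI$, the matrix $\mathbb E\Sigma$ at $(0,R_r)$ dominates its value at $(0,rI)$. The latter equals $2F_d'(r)I$, by invariance under signed permutations of the rows. Thus
$$\frac d{dr}F(0,R_r)\ge\langle\Pi_{>r},I\rangle F_d'(r),\qquad\text{and so}\qquad F(0,R)\ge\frac1k\sum_iF_d(\lambda_i).$$

In the definition of $\Omega(s,R)$, choose $A$ with the same eigenvectors as $R$ and eigenvalues $q_i=1-2F_d'(\lambda_i)\in[0,1]$. The $q_i$ are nonincreasing in $i$, and $\lambda_i$ maximizes $F_d(r)-r(1-q_i)/2$. It follows that
$$\Phi(0)\ge\frac1k\sum_ij_d(sv_i^2)-\frac\varepsilon2,$$
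where $j_d$ is defined like $j$, with $F_d$ in place of $F_\infty$.

Compactness of $[0,1]$ and pointwise convergence of $F_d$ give $\liminf j_d\ge j$. The functions $j_d$ are uniformly Lipschitz, so letting $\varepsilon\to0$ proves (6).

In case (a), the right side of (6) equals $J(s)$, by minimizing separately for each $v$. In case (b), $I_\star$ is jointly concave, and $0\le\partial_tI_\star\le\frac12$, as seen by taking the constant polynomial $\mathsf p=\gamma$. Hence $\sup_r\{I_\star(t,r)-r(1-q)/2\}$, when finite, is concave in $t$ with slopes in $[0,\frac12]$. By Legendre duality it equals $\min_{e\in[0,1]}\{\mathsf C(q,e)+te/2\}$. Substituting $t=sa_2^2$ gives $j(s)=J(s)$. ∎

## VI. Proof of Theorem 4

The posterior of $W$ in the model (1) is not log-concave in general. We change variables so that it becomes log-concave, and then approximate its mean by an iteration built from matrix operations.

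### A. A Log-Concave Parametrization

Write $B=OD$, where $D=(B^TB)^{1/2}$ and $O$ has $d$ orthonormal columns. Put
$$X=O^TW,\qquad \Gamma=\begin{pmatrix}I&X\\X^T&S\end{pmatrix}.$$
Then $S-X^TX=W_\perp^TW_\perp$, where $W_\perp\in\mathbb R^{(k-d)\times d}$ is the component of $W$ orthogonal to $O$.

The image of Lebesgue measure under $W_\perp\mapsto W_\perp^TW_\perp$ has density proportional to the determinant raised to the power $(k-2d-1)/2$. Also $\det\Gamma=\det(S-X^TX)$. The posterior $\pi$ of $(X,S)$ therefore has density proportional to $e^{-dH}$ on $\{\Gamma\succ0\}$, where
$$H=\frac{1+r}2\operatorname{tr}S-\sqrt r\operatorname{tr}(DX)+\frac12\|Y-\sqrt tS\|_F^2-\beta_d\log\det\Gamma,\qquad \beta_d=\frac{k-2d-1}{2d}.$$
Since $\gamma>2$, the coefficient $\beta_d$ has a positive limit. Since $\Gamma$ is affine in $(X,S)$, the function $H$ is convex.

The Gram matrix of $(B,W)$ is $\operatorname{diag}(D,I)\,\Gamma\operatorname{diag}(D,I)$. Moreover, $(B,W)$ is obtained from the $k\times2d$ Gaussian matrix $(Z_0,W)$ by a fixed invertible block transformation. Standard bounds on extreme singular values [24] give $\kappa>0$ such that the spectrum of $\Gamma$ lies in $[\kappa,1/\kappa]$ except with exponentially small probability. They also show that each fixed moment of $\|\Gamma^{\pm1}\|_{\rm op}$ is bounded for large $d$.

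Choose $\psi\in C^2(\mathbb R)$ equal to $-\log$ on $[\kappa,1/\kappa]$, with $\psi''$ bounded above and below by positive constants. Define $\tilde H$ by replacing $-\log\det\Gamma$ with $\operatorname{tr}\psi(\Gamma)$, and let $\tilde\pi\propto e^{-d\tilde H}$. The Hessian of $\tilde H$ lies between two positive constants that do not depend on $d$.

The logarithmic Sobolev and transportation inequalities for $\tilde\pi$ [25] bound the quadratic Wasserstein distance:
$$\mathbb E\,\mathcal W_2^2(\pi,\tilde\pi)\le C\,\mathbb E\int\|\nabla H-\nabla\tilde H\|_F^2\,d\pi=o(1). \tag{15}$$
For the last step, a posterior draw of $\Gamma$ has the same law as $\Gamma$, and the two gradients agree when its spectrum lies in $[\kappa,1/\kappa]$.

### B. Polynomial Approximation of the Posterior Mean

Starting from $\Theta_0=0$, define
$$\Theta_{n+1}=\Theta_n-\eta\nabla\tilde H(\Theta_n)+\sqrt{2\eta/d}\;\xi_n,\qquad\Theta_n=(X_n,S_n),$$
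where the $\xi_n$ are independent standard Gaussians in the space of pairs $(X,S)$.

We use [26, Theorem 1]. It states that for a potential on $\mathbb R^p$ with Hessian between $a$ and $b$, the Langevin iteration with step $h\le2/(a+b)$ satisfies
$$\mathcal W_2(\text{law at step }n,\text{target})\le(1-ah)^n\,\mathcal W_2(\text{initial law},\text{target})+1.65\,\frac ba\sqrt{hp}.$$
Here the potential is $d\tilde H$, the step is $h=\eta/d$, and $p=O(d^2)$. By (15), the squared initial distance has expectation $O(d)$. Given $\varepsilon>0$, we can therefore choose $\eta$ and $n$, independent of $d$, so that for large $d$,
$$\mathbb E\big\|\mathbb E[S\mid Y,B]-\mathbb E[S_n\mid Y,B]\big\|_F^2\le\varepsilon d .$$

The gradient $\nabla\tilde H$ consists of affine terms in $(S,Y,D)$ and blocks of $\psi'(\Gamma)$. Outside an event of exponentially small probability, $Y$, $D$ and the matrices $\xi_i/\sqrt d$ have bounded operator norms, and so do the first $n$ iterates.

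Approximate $\psi'$ and the square root uniformly by polynomials on the relevant intervals, and replace $\beta_d$ by its limit. The map $\Gamma\mapsto\psi'(\Gamma)$ is Lipschitz in Frobenius norm, so the errors grow by a bounded factor over $n$ steps. Thus $S_n$ is within $\varepsilon d$, in mean squared Frobenius norm, of a fixed noncommutative polynomial in $Y$, $B^TB$, the normalized Gaussian matrices and their transposes. The exceptional event is negligible, since all moments involved grow polynomially in $d$.

Now integrate out the $\xi_i$. By the genus expansion [23], each monomial becomes a finite sum of words in $(Y,B^TB)$, multiplied by normalized traces of such words and by nonpositive powers of $d$. The normalized traces converge to constants in every $L^p$. Hence there is a fixed polynomial $\mathsf p$ with
$$\limsup_d\frac1d\,\mathbb E\big\|\mathbb E[S\mid Y,B]-\mathsf p(Y,B^TB)\big\|_F^2\le C\varepsilon .$$

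This proves $\liminf\frac1k\mathsf{mmse}(S\mid Y,B)\ge M_\star(t,r)$. The matching upper bound holds because every polynomial is an estimator. Finally, $I(W;Y,B)/N$ equals $\frac12\log(1+r)$ at $t=0$, and its derivative in $t$ is $\frac1{2k}\mathsf{mmse}(S\mid Y,B)$. Dominated convergence completes the proof. ∎

## VII. Proof of Theorem 1

Let $\mathcal I$ be any subsequential limit of $\mathcal I_d$. It is Lipschitz and concave in each variable, with $0\le2\partial_s\mathcal I\le\rho$. By Theorems 2 and 3,
$$\partial_\alpha\mathcal I=\Psi(2\partial_s\mathcal I)\ \text{ a.e.},\qquad \mathcal I(0,s)=J(s). \tag{16}$$

### A. Convergence of the MI

Let $\Psi_\varepsilon$ be smooth, concave, nondecreasing and within $\varepsilon$ of $\Psi$ on $[0,\rho]$.

For the upper bound, fix $\theta$, and put $E=\mathsf E(\theta)$ and $b=2\Psi'_\varepsilon(E)$. By concavity,
$$\partial_\alpha\mathcal I-b\,\partial_s\mathcal I\le\Psi(E)-\frac{bE}2+2\varepsilon\quad\text{a.e.}$$
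Integrating along almost every line of slope $-b$ and using continuity gives
$$\mathcal I(\alpha,0)\le J(\alpha b)+\alpha\Big[\Psi(E)-\frac{bE}2+2\varepsilon\Big]\le\mathsf C(\theta)+\alpha\Psi(E)+2\alpha\varepsilon .$$

For the lower bound, let $\mathcal I^\eta$ be a smooth average of the translates of $\mathcal I$ by vectors in $[0,\eta]^2$. Put $e=2\partial_s\mathcal I^\eta$ and $b=2\Psi'_\varepsilon(e)$. By (16), the residual $\partial_\alpha\mathcal I^\eta-\Psi(e)$ tends to zero in $L^1_{\rm loc}$ as $\eta\to0$.

Solve $s'(a)=-b(a,s(a))$ backward from $s(\alpha)=s_0\in[0,\varepsilon]$. The velocity $b$ is nonnegative and bounded uniformly in $\eta$. It is also nondecreasing in $s$, so $\partial s(a)/\partial s_0\ge1$. A change of variables shows that, for some $s_0$, the integral of the absolute residual along the path is $o_\eta(1)$.

Put $\bar s=\int_0^\alpha b\,da$. Choose $\theta$ within $\varepsilon$ of the infimum defining $J(\bar s)$, and let $E=\mathsf E(\theta)$. Concavity gives $\Psi_\varepsilon(e)-be/2\ge\Psi_\varepsilon(E)-bE/2$, and so
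$$\begin{aligned}\mathcal I^\eta(\alpha,s_0)&=\mathcal I^\eta(0,s_0+\bar s)+\int_0^\alpha\Big(\partial_\alpha\mathcal I^\eta-\frac{be}2\Big)da\\&\ge J(\bar s)-\frac{\bar sE}2+\alpha\Psi(E)-C\varepsilon-o_\eta(1)\\&\ge\mathsf C(\theta)+\alpha\Psi(E)-C\varepsilon-o_\eta(1).\end{aligned}$$

Letting $\eta\to0$ and then $\varepsilon\to0$ shows that $\mathcal I(\alpha,0)=\mathcal I_{\rm RS}(\alpha)$. This holds for every subsequential limit, which proves (i).

### B. Convergence of the MMSE

Suppose that $\mathcal I_{\rm RS}$ is differentiable at $\alpha$, and put $E_*=\mathcal M_{\rm RS}(\alpha)$. Take points $(\alpha',s')\to(\alpha,0)$, with $\alpha'>\alpha$ and $s'>0$, at which $\mathcal I$ is differentiable. Concavity in the first variable gives $\partial_\alpha\mathcal I(\alpha',s')\to\Psi(E_*)$. By Theorem 2 and Lemma 6, it follows that $2\partial_s\mathcal I(\alpha',s')\to E_*$.

With $m'=\lfloor\alpha'N\rfloor$, the law of total variance gives
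$$V_{m,0}\ge\mathbb E[V_{m',s'}\mid\mathcal D_{m,0}].$$
Theorem 2(ii) then yields $\mathbb E(E_*-V_{m,0})_+\to0$. Theorem 2(i) gives $\mathbb E\Psi(V_{m,0})\to\Psi(E_*)$, and Lemma 7(iii) gives $\mathbb E(V_{m,0}-\rho)_+\to0$.

Since $\Psi$ is strictly increasing on $[0,\rho]$, these three facts imply that $V_{m,0}\to E_*$ in $L^1$. The MMSE in (ii) equals $\mathbb EV_{m,0}$. ∎

## VIII. Conclusion

We have determined the Bayes-optimal MI and MMSE of wide two-layer networks when the sample size is proportional to the number of weights. The replica prediction is exact when the quadratic Hermite component vanishes or the width is sublinear. For ReLU-type activations with Gaussian weights, equal readouts and $\gamma>2$, the exact answer involves the function $M_\star$. For $\gamma\le2$, the only missing step is the limit of the matrix model (1).

## Appendix: Proofs of Results in Section III

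### A. Proof of Lemma 5

The observation $U+Z$ can be generated by adding the outputs of the parallel channels $\tilde U+\sqrt{1-\eta}\,Z'$ and $U-\tilde U+\sqrt\eta\,Z''$. Its MI is at most the sum of theirs. By the I-MMSE relation, the first is at most $I(\tilde U;\tilde U+Z)+\frac{\eta}{2(1-\eta)}\mathbb E\|\tilde U\|^2$. The second is at most $\mathbb E\|U-\tilde U\|^2/(2\eta)$. ∎

### B. Proof of Lemma 6

Continuity follows from Lemma 5, applied conditionally on $G$, because $\varphi(\sqrt{\rho-E}\,G+\sqrt E\,G')$ is continuous in $L^2$ as a function of $E$.

Let $y=\varphi(\sqrt{\rho/p}\sum_{j\le p}G_j)+Z$. Then
$$I(y;G_1,\dots,G_j)=\Psi(\rho)-\Psi(\rho-j\rho/p).$$
By independence, the increments in $j$ equal $I(G_{j+1};y,G_1,\dots,G_j)$, and by exchangeability these are nondecreasing. Hence $x\mapsto\Psi(\rho)-\Psi(\rho-x)$ is convex. It vanishes at zero, and it is positive elsewhere because $y$ is correlated with each $G_j$. It is therefore strictly increasing. ∎

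### C. Proof of Lemma 7

(i) Write $f-f_L=k^{-1/2}\sum_iv_i\zeta_{w_i}$, where $\zeta_w(x)=\sum_{\ell\ge0}\delta_\ell(\|w\|)h_\ell(w^Tx/\|w\|)$. By independence,
$$\mathbb E\|f-f_L\|^2\le C\,\mathbb E\|\zeta_w\|^2+Ck\|\mathbb E\zeta_w\|^2 .$$
The norm $\|w\|$ concentrates at one, and dilations of $\sigma$ are continuous in Gaussian $L^2$. Hence $\mathbb E\|\zeta_w\|^2\to\sum_{\ell>L}a_\ell^2$.

Let $\chi$ be the cosine of the angle between independent rows $w,w'$. Then
$$\|\mathbb E\zeta_w\|^2=\sum_\ell\mathbb E\big[\delta_\ell(\|w\|)\delta_\ell(\|w'\|)\chi^\ell\big].$$
The function $\delta_0(a)=\mathbb E\sigma(aG)$ is smooth in $a^2$ near one and vanishes at one. The variable $\|w\|^2$ has mean one and variance $O(1/d)$. So the term $\ell=0$ is $O(d^{-2})$.

The term $\ell=1$ vanishes by symmetry. By Cauchy–Schwarz, the remaining terms sum to at most $\mathbb E\|\zeta_w\|^2(\mathbb E\chi^4)^{1/2}\le C\,\mathbb E\|\zeta_w\|^2/d$. Since $k=O(d)$, (i) follows.

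(ii) The derivative of $T_\ell$ in a direction $D$ is a sum of $\ell$ tensors. With $\mathsf V=\operatorname{diag}(v)$, each has squared norm
$$\frac1k\operatorname{tr}\big(D^T\mathsf V(WW^T)^{\circ(\ell-1)}\mathsf VD\big)\le CK^{2(\ell-1)}|D|^2,$$
because the operator norm is submultiplicative for the entrywise product. Integrate along the segment from $W$ to $\tilde W$.

(iii) We have $\|T_\ell\|^2=\frac1k\sum_{i,j}v_iv_j(w_i^Tw_j)^\ell$. The diagonal terms converge to $\int v^2d\nu$ in $L^1$.

For $\ell=1$, the off-diagonal sum has mean zero and variance $O(1/d)$. For $\ell\ge2$, its $L^1$ norm is $O(kd^{-\ell/2})$. For $\ell=2$ in case (b), it converges to $\gamma$ by the Marchenko–Pastur law. Part (i) now gives the claim for $f$. ∎

### D. Proof of Lemma 8

By Lemma 7(i), we may replace each $f^j$ by $f^j_L$. We may also assume that all the weight matrices have operator norm at most $K$ and that $\|h\|\le C$, since the probability of the complement can be made arbitrarily small.

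The second-order Poincaré inequality [21, Theorem 2.2] bounds the total variation distance between the law of the centered variable $h(x)$ and $\mathcal N(0,\|h\|^2)$ by
$$\frac{2\sqrt5}{\|h\|^2}\big(\mathbb E_x\|\nabla h\|^4\big)^{1/4}\big(\mathbb E_x\|\nabla^2h\|^4_{\rm op}\big)^{1/4}.$$
The gradient factor is bounded by hypercontractivity, since $h$ has degree at most $L$.

The Hessian of $f_L$ has the form $k^{-1/2}W^T\operatorname{diag}(v_ip_i(w_i^Tx))W$, where the $p_i$ are polynomials of bounded degree with bounded coefficients. The Hessian factor is therefore $O(k^{-1/2}(\log k)^{L/2})$.

This proves the claim on the event $\|h\|\ge\eta$. On the event $\|h\|<\eta$, both terms in the claim are within $\eta$ of one. ∎

### E. Proof of Lemma 9

We treat the samples, the white noise and the weights in turn.

*Samples.* Deleting sample $\mu$ changes $\imath$ by the difference between $\log\mathsf n(z_\mu)$ and the log predictive density of $y_\mu$ given the other data. By (4), these changes are uniformly integrable. Starting from $(W,\mathcal Z)$, reveal the pairs $(x_\mu,z_\mu)$ one at a time. The resulting Doob martingale has uniformly integrable differences. The weak law of large numbers for such martingales gives $\mathbb E|\imath-\mathbb E[\imath\mid W,\mathcal Z]|=o(N)$.

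*White noise.* By (3) and the Gaussian Poincaré inequality, the variance due to $\mathcal Z$ is at most $sN\,\mathbb E\|f\|^2=O(N)$.

*Weights.* Let $\bar\imath=\mathbb E[\imath\mid W]\ge0$. For an event $A$ determined by $W$, with $\mathbb P(A)\ge\eta$,
$$\mathbb E[\bar\imath\mid A]=I_A+D_{\rm KL}(P_{\mathcal D\mid A}\,\|\,P_{\mathcal D}),$$
where $I_A$ is the MI under the prior conditioned on $A$. The divergence is at most $\log(1/\eta)$.

It suffices to show that $I_A-I_m=o(N)$ for every such sequence of events. Indeed, applying this to the events $\{\pm(\bar\imath-I_m)>\varepsilon N\}$ shows that their probabilities tend to zero. Then $\mathbb E|\bar\imath-I_m|=2\mathbb E(I_m-\bar\imath)_+=o(N)$.

The $d$ columns of $W$ are independent. Marton's inequality [22] couples $W$ with a matrix $\tilde W$ drawn from the conditioned prior, so that the expected number of differing columns is at most $\sqrt{(d/2)\log(1/\eta)}$.

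Under both laws, the coordinates of $T_1$ and the column norms divided by $\sqrt k$ have fourth moments $O(d^{-2})$. Cauchy–Schwarz therefore gives
$$\mathbb E\|T_1(W)-T_1(\tilde W)\|^2\to0,\qquad\mathbb E|W-\tilde W|^2\to0.$$
Lemma 7 then yields $\mathbb E\|f-\tilde f\|^2\to0$.

The variable $f(x)$ is asymptotically Gaussian, and $\varphi$ is continuous almost everywhere. Uniform integrability thus gives $\mathbb E(\varphi(f(x))-\varphi(\tilde f(x)))^2\to0$. Finally, apply Lemma 5 in both directions, conditionally on $x^m$, to
$$U=\big(\varphi(f(x_1)),\dots,\varphi(f(x_m)),\sqrt{sN}f\big)$$
and its counterpart for $\tilde W$. This gives $I_A-I_m=o(N)$. ∎

## References

[1] G. Reeves and H. D. Pfister, "The replica-symmetric prediction for compressed sensing with Gaussian matrices is exact," arXiv:1607.02524, 2016.

[2] H. Schwarze, "Learning a rule in a multilayer neural network," *J. Phys. A*, 1993.

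[3] B. Aubin, A. Maillard, J. Barbier, F. Krzakala, N. Macris, and L. Zdeborová, "The committee machine: Computational to statistical gaps in learning a two-layers neural network," *NeurIPS*, 2018.

[4] J. Barbier, F. Krzakala, N. Macris, L. Miolane, and L. Zdeborová, "Optimal errors and phase transitions in high-dimensional generalized linear models," *PNAS*, 2019.

[5] H. Cui, F. Krzakala, and L. Zdeborová, "Bayes-optimal learning of deep random networks of extensive-width," *ICML*, 2023.

[6] F. Camilli, D. Tieplova, E. Bergamin, and J. Barbier, "Information-theoretic reduction of deep neural networks to linear models in the overparametrized proportional regime," *COLT*, 2025.

[7] A. Maillard, E. Troiani, S. Martin, F. Krzakala, and L. Zdeborová, "Bayes-optimal learning of an extensive-width neural network from quadratically many samples," *NeurIPS*, 2024.

[8] Y. Xu, A. Maillard, L. Zdeborová, and F. Krzakala, "Fundamental limits of matrix sensing: Exact asymptotics, universality, and applications," *COLT*, 2025.

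[9] J. Barbier, F. Camilli, M.-T. Nguyen, M. Pastore, and R. Skerk, "Statistical mechanics of extensive-width Bayesian neural networks near interpolation," and "Statistical physics of deep learning: Optimal learning of a multi-layer perceptron near interpolation," arXiv preprints, 2025.

[10] J. Barbier, J. Ko, and A. A. Rahman, "A multiscale cavity method for sublinear-rank symmetric matrix factorization," arXiv preprint, 2024.

[11] R. H. Morsi and A. A. Rahman, "Equivalence of fixed-rank and rank-one even-order symmetric tensor factorization," arXiv:2609.06971, 2026.

[12] J.-C. Mourrat, "Hamilton–Jacobi equations for finite-rank matrix inference," *Ann. Appl. Probab.*, 2020; "Nonconvex interactions in mean-field spin glass models," *Probab. Math. Phys.*, 2021.

[13] H.-B. Chen, J.-C. Mourrat, and J. Xia, "Statistical inference of finite-rank tensors," *Ann. H. Lebesgue*, 2022.

[14] J. Barbier and N. Macris, "The adaptive interpolation method: A simple scheme to prove replica formulas in Bayesian inference," *Probab. Theory Related Fields*, 2019.

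[15] A. Montanari and B. Saeed, "Universality of empirical risk minimization," *COLT*, 2022.

[16] A. Guionnet and D. Shlyakhtenko, "Free diffusions and matrix models with strictly convex interaction," *Geom. Funct. Anal.*, 2009.

[17] D. Jekel, "An elementary approach to free entropy theory for convex potentials," *Anal. PDE*, 2020.

[18] D. Guo, S. Shamai, and S. Verdú, "Mutual information and minimum mean-square error in Gaussian channels," and M. Zakai, "On mutual information, likelihood ratios, and estimation error for the additive Gaussian channel," *IEEE Trans. Inf. Theory*, 2005.

[19] M. Payaró and D. P. Palomar, "Hessian and concavity of mutual information, differential entropy, and entropy power in linear vector Gaussian channels," *IEEE Trans. Inf. Theory*, 2009.

[20] S. Boucheron, G. Lugosi, and P. Massart, *Concentration Inequalities*. Oxford University Press, 2013.

[21] S. Chatterjee, "Fluctuations of eigenvalues and second order Poincaré inequalities," *Probab. Theory Related Fields*, 2009.

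[22] K. Marton, "A simple proof of the blowing-up lemma," *IEEE Trans. Inf. Theory*, 1986.

[23] J. A. Mingo and R. Speicher, *Free Probability and Random Matrices*. Springer, 2017; C. E. I. Redelmeier, "Real second-order freeness and the asymptotic real second-order freeness of several real matrix models," *Int. Math. Res. Not.*, 2014.

[24] M. Rudelson and R. Vershynin, "Non-asymptotic theory of random matrices: Extreme singular values," *Proc. ICM*, 2010; Z. Chen and J. J. Dongarra, "Condition numbers of Gaussian random matrices," *SIAM J. Matrix Anal. Appl.*, 2005.

[25] D. Bakry, I. Gentil, and M. Ledoux, *Analysis and Geometry of Markov Diffusion Operators*. Springer, 2014.

[26] A. S. Dalalyan and A. Karagulyan, "User-friendly guarantees for the Langevin Monte Carlo with inaccurate gradient," *Stochastic Process. Appl.*, 2019.
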